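\documentclass{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\dist}{\mathop{\mathrm{dist}}\nolimits}
\newcommand{\inter}{\mathop{\mathrm{int}}\nolimits}

\title{Metrics with exceptional holonomy and prescribed periods on open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every $G_2$-structure on an open 7-manifold, and every
$\Spin(7)$-structure on an open 8-manifold, is homotopic to a torsion-free
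structure with full holonomy. The cohomology classes of the defining forms can
be prescribed arbitrarily. The proof solves the constraint equations on the
hypersurfaces of a triangulation and then extends an approximation of the
solution off these hypersurfaces. As an application, we show that every
$SU(3)$-structure on a closed 6-manifold is homotopic to a half-flat one, again
with arbitrary cohomology classes.
\end{abstract}

\section{Introduction}

This paper concerns the existence of Ricci-flat metrics with holonomy $G_2$ or
$\Spin(7)$. Let us first recall what is known. A $G_2$-structure on a
7-manifold is given by a positive 3-form $\varphi$, which determines a metric
and the dual 4-form $\psi$. The structure is torsion-free if
\begin{align}\label{intro_G2}
d\varphi=0,\qquad d\psi=0.
\end{align}
A $\Spin(7)$-structure on an 8-manifold is given by a Cayley 4-form, and it is
torsion-free if this form is closed. We call the cohomology classes of the
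defining forms the \emph{periods}. R.~Bryant found local solutions with full
holonomy in~\cite{RB87}. Complete examples were constructed by R.~Bryant and
S.~Salamon~\cite{RBSS89}, and closed ones by D.~Joyce~\cite{DJ00}. Many more
are now available; see, for instance,~\cite{FHN21}.

The basic existence problem is to decide which homotopy classes of structures,
and which periods, are realized by torsion-free structures on a given manifold
$M$. When $M$ is closed, there are obstructions, such as
$[\varphi]\cup[\psi]>0$, and no general sufficient condition is known. We
study the problem when $M$ is \emph{open}, that is, connected, noncompact and
without boundary. Completeness of the metric is not required. M.~Gromov's
$h$-principle~\cite{MG86,EM02} then gives approximate solutions. It does not
give exact ones, because the equations do not define an open relation and their
solutions obey unique continuation. One can also pull back a known example by
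an immersion. This produces torsion-free structures on many open manifolds, but
their periods are pulled back as well. Immersions into $\R^7$, for example,
give only exact forms.

There is a companion problem on closed manifolds. A hypersurface in a solution
of~\eqref{intro_G2} inherits an $SU(3)$-structure $(\omega,\Omega)$ with
\begin{align}\label{intro_HF}
d\,\mathrm{Re}\,\Omega=0,\qquad d(\omega^2)=0.
\end{align}
Such structures are called half-flat~\cite{NH01,SCSS02}. They form the
constraint set of N.~Hitchin's Hamiltonian system, whose phase space is
attached to a pair of classes in $H^3\times H^4$. Is this set nonempty for
every pair? Left-invariant examples have been studied in depth; see,
e.g.,~\cite{DC11}. The closest general results we know are the $h$-principles
of D.~Crowley and J.~Nordstr\"om for coclosed $G_2$-structures~\cite{DCJN15},
and of S.~Donaldson~\cite{SD18} and L.~Mayther~\cite{LM23} for closed stable
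3-forms and 4-forms in dimension six. The latter two treat the forms
in~\eqref{intro_HF} separately. They do not address the seven nonlinear
equations that make these forms compatible.

The idea of solving near a hypersurface comes from A.~Pulemotov's work~\cite{AP13} on the equation
$\mathrm{Ric}(G)=T$ for diagonal metrics depending on one variable. He showed
that the condition imposed on the boundary data by the Gauss equation is the
only obstruction to solving the problem near the boundary. Following
D.~DeTurck~\cite{DDT81}, he removed the degeneracy of the system by means of an
auxiliary unknown. He proved uniqueness by examining the last level up to which
two solutions agree. We take analogous steps, without symmetry, for all the
hypersurfaces of a triangulation at once. We solve the constraints on them, add
an unknown that compensates for the degeneracy, and show by a last-level
argument that this unknown vanishes. Smooth solutions of the constraints need
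not extend off a hypersurface~\cite{RB10,AMM13}, so we allow the data to change
slightly in the process.

The main result is Theorem~\ref{thm_main} in Section~\ref{sec_main}. It says
that, on an open manifold of dimension 7 or 8, every homotopy class and every
choice of periods is realized by a torsion-free structure with full holonomy.
Section~\ref{sec_forms} contains the background, and
Section~\ref{sec_constraints} deals with the constraints. In
Section~\ref{sec_closed}, Theorem~\ref{thm_HF} answers the question about
half-flat structures in the affirmative. These are existence theorems; we make
no claim about families of solutions.

Throughout the paper, we fix $p>8$ and a H\"older exponent $a\in(1-\frac1p,1)$.
Forms of class $W^{1,p}$ or $C^a$ appear in the proofs, but the final
structures are smooth.

\section{Forms near a hypersurface}\label{sec_forms}

The standard facts about $G_2$ and $\Spin(7)$ used below can be found
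in~\cite{RB87,DJ00,NH01}. On $\R^7$, put $\mu=e^{4567}$,
$\omega_1=e^{45}+e^{67}$, $\omega_2=e^{46}+e^{75}$, $\omega_3=e^{47}+e^{56}$,
and
\begin{align*}
\varphi_0&=e^{123}-e^1\wedge\omega_1-e^2\wedge\omega_2-e^3\wedge\omega_3,\\
\psi_0&=\mu-e^{23}\wedge\omega_1-e^{31}\wedge\omega_2-e^{12}\wedge\omega_3.
\end{align*}
We treat the two dimensions together. If $n=7$, let
$\Lambda=\Lambda^3\oplus\Lambda^4$ and $\alpha_0=(\varphi_0,\psi_0)$. If $n=8$,
let $\Lambda=\Lambda^4$ and $\alpha_0=e^0\wedge\varphi_0+\psi_0$. Write
$\Lambda'$ for the corresponding space with degrees lowered by one, and
$\cO\subset\Lambda$ for the $GL(n)$-orbit of $\alpha_0$. The same letters
denote the associated bundles over an $n$-manifold. A \emph{structure} is a
section of $\cO$. It is torsion-free when it is closed.

For $n=7$, the orbit $\cO$ is the graph of the map
$\Theta(\varphi)=*_\varphi\varphi$ over the open set of positive 3-forms, and
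we put $N_\alpha=0\oplus\Lambda^4$. For $n=8$, let $N_\alpha$ be the orthogonal
complement of $T_\alpha\cO$ in the metric of $\alpha$. If $c>0$ is small, the
map $(\alpha,e)\mapsto\alpha+e$, where $\alpha\in\cO$, $e\in N_\alpha$ and
$|e|_\alpha<c$, is a diffeomorphism onto an invariant open set $\cU$. This is
clear for $n=7$. For $n=8$, it follows from the inverse function theorem once
we know that the linear maps carrying some form near $\alpha_0$ to another such
form lie in a compact subset of $GL(8)$. They do, because
$|(i_Xi_Y\alpha)^2\wedge\alpha|$ is comparable to $|X\wedge Y|^2$ for $\alpha$
near $\alpha_0$, and this bounds their singular values above and below.

Let $\Pi:\cU\to\cO$ be the resulting retraction, and put
$E(\alpha)=\alpha-\Pi(\alpha)$. Norms at $\alpha\in\cU$ are taken in the metric
$g_\alpha$ of $\Pi(\alpha)$. We write $\pi(\alpha)$ for the projection of
$\Lambda$ onto $T_{\Pi(\alpha)}\cO$ along $N_{\Pi(\alpha)}$. On $\cO$, we have
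$DE=1-\pi$.

Suppose $n=7$ and $\psi=\Theta(\varphi)$. The bilinear form
$\varphi''\wedge D\Theta(\varphi')$ is symmetric, being a multiple of the
Hessian of the volume form. Equivariance gives
$D\Theta(\xi\wedge i_Y\varphi)=\xi\wedge i_Y\psi$. Taking
$\varphi''=\xi\wedge i_Y\varphi$ with $\xi$ arbitrary, we find
\begin{align}\label{alg_id}
i_Y\varphi\wedge D\Theta(\varphi')=i_Y\psi\wedge\varphi'.
\end{align}
For a 4-form $S$, let $\cB S$ be the map $Y\mapsto i_Y\varphi\wedge dS$.
Formula~\eqref{alg_id} gives
$(\cB\Theta(\varphi))(Y)=-i_Y\Theta(\varphi)\wedge d\varphi$. Hence we have the
Bianchi identity
\begin{align}\label{Bianchi}
\cB E(\alpha)=0\quad\mbox{for every closed $W^{1,p}$ section $\alpha$ of $\cU$.}
\end{align}

Given a subspace $V\subset\R^n$, let $I_V\subset\Lambda$ be the space of forms
whose restriction to $V$ is zero.

\begin{lemma}\label{lem_restr}
Let $\alpha\in\cO$, and let $H=\ker\nu$ be a hyperplane. Then
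$T_\alpha\cO\cap I_H=\{\nu\wedge i_Y\alpha\,|\,Y\in\R^n\}$. If $n=8$, then
$T_\alpha\cO+I_H=\Lambda$. If $n=7$, restriction to $H$ is a submersion of
$\cO$ onto a $GL(H)$-orbit $\cC$ of codimension~7. The tangent space of $\cC$
at $\alpha|_H$ is the common kernel of the maps
\begin{align*}
\ell_Y(\rho,\sigma)=(i_Y\varphi)|_H\wedge\sigma-(i_Y\psi)|_H\wedge\rho,
\qquad Y\in\R^7,
\end{align*}
where $\alpha=(\varphi,\psi)$.
\end{lemma}

\begin{proof}
Both groups act transitively on hyperplanes. The restrictions therefore form
one $GL(H)$-orbit, and the restriction map is a submersion by equivariance. For
$n=8$, this is the open orbit of $\psi_0$. For $n=7$, the stabilizer has Lie
algebra $\mathfrak{su}(3)$, so the orbit has dimension 28 in a space of
dimension 35. Thus $T_\alpha\cO\cap I_H$ has dimension $43-35=8$ or $35-28=7$.
It contains the forms $\nu\wedge i_Y\alpha$. These are nonzero for $Y\ne0$,
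since $\mathfrak{so}(n)$ has no elements of rank one. Finally, $\ell_Y$
vanishes on $T\cC$ by~\eqref{alg_id}, and $\ell_Y\ne0$ for $Y\ne0$ because
$i_Y\varphi$ has rank~6.
\end{proof}

Let $n=7$ and $H=\ker e^1\cong\R^6$. Put
\begin{align*}
\theta_0=\alpha_0|_H=(-e^2\wedge\omega_2-e^3\wedge\omega_3,\
\mu-e^{23}\wedge\omega_1).
\end{align*}
Using the volume form $e^{23}\wedge\mu$, regard
$\ell=(\ell_{e_1},\ldots,\ell_{e_7})$ as a map to $\R^7$. Choose a smooth
defining function $\Phi$ for $\cC$ near $\theta_0$ with
\begin{align*}
\Phi(\theta_0+w)=\ell(w)+Q(w)+O(|w|^3),
\end{align*}
where $Q$ is quadratic. The equations $\Phi=0$ play the role of the Gauss and
Codazzi equations.

\begin{lemma}\label{lem_symbol}
The following statements hold.
\begin{enumerate}
\item For every nonzero complex covector $\xi$ on $H$, the map
$b\mapsto\ell(\xi\wedge b)$ is onto $\mathbb C^7$. Consequently,
$T_\alpha\cO+I_V=\Lambda$ whenever $\alpha\in\cO$ and $\dim V\le5$.
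\item Every unit vector in $\R^7$ equals $Q(\xi\wedge b)$ for some real $\xi$
and $b$ with $\ell(\xi\wedge b)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $\xi$ by setting $\xi(e_1)=0$. If $Y\in\mathbb C^7$ annihilates the
range, then $\xi\wedge i_Y\alpha_0$ restricts to zero on $H$. By
Lemma~\ref{lem_restr}, there is $Y'$ such that $\xi\otimes Y-e^1\otimes Y'$
lies in $\mathfrak g_2\otimes\mathbb C$. Being skew, this element corresponds
to a 2-form $\lambda\,\xi\wedge e^1$. The algebra $\mathfrak g_2$ is orthogonal
to all the forms $i_X\varphi_0$, so
$\lambda\,\varphi_0(e_1,\xi^\sharp,\cdot)=0$. Since $i_{e_1}\varphi_0$ is
nondegenerate on $H$, we get $\lambda=0$ and then $Y=0$. The assertion about
$V$ follows by taking $\xi$ real and $V\subset\ker\xi\subset H$.

For the second statement, put $\kappa=e^{45}-e^{67}$ and
$\varpi=c_1\omega_1+c_2\omega_2$, where $c_1^2+c_2^2=1$. The hyperbolic
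rotations of the plane spanned by $\varpi$ and $\kappa$ lie in $SO_0(3,3)$, so
they are induced by elements of $SL(4,\R)$. They move $\theta_0$ along a curve
in $\cC$ of the form
\begin{align*}
\theta_0-(c_2e^2,\,c_1e^{23})\wedge\big(t\kappa+\tfrac12t^2\varpi\big)+O(t^3).
\end{align*}
Its velocity $w$ at $t=0$ is divisible by $e^2$. Expanding $\Phi=0$ along the
curve, we obtain $\ell(w)=0$ and
\begin{align*}
Q(w)=\tfrac12\,\ell(c_2e^2\wedge\varpi,\,c_1e^{23}\wedge\varpi)
=(c_2^2-c_1^2,\,-2c_1c_2,\,0,\ldots,0).
\end{align*}
Here we used
$(i_{e_1}\alpha_0)|_H=(e^{23}-\omega_1,\,e^3\wedge\omega_2-e^2\wedge\omega_3)$
and $(i_{e_2}\alpha_0)|_H=(-\omega_2,\,-e^3\wedge\omega_1)$; the other five
components vanish term by term. The restriction of $Q$ to $\ker\ell$ does not
depend on the choice of $\Phi$, so it is $SU(3)$-equivariant. As $SU(3)$ is
transitive on the unit sphere of $H$, all unit vectors occur.
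\end{proof}

We also need two analytic lemmas. The first combines Bogovski\u\i's operator
with an algebraic argument going back to K.~T.~Smith~\cite{KS70};
cf.~\cite{MOT23}.

\begin{lemma}\label{lem_Bog}
Let $L$ be a homogeneous first-order operator with constant coefficients on
$\R^m$ whose symbol is surjective at every nonzero complex covector. Fix an
open ball $B$. There exist a finite-dimensional space $\cK$ of vector-valued
polynomials and a linear operator $R$ with the following properties.
\begin{enumerate}
\item If $f$ is supported in a compact convex set $D\supset B$, then so is
$Rf$. On such $f$, the operator $R$ is bounded from $L^p$ to $W^{1,p}$ and from
$C^a$ to $C^{1,a}$. The bounds depend on $D$ only through its diameter.
\item The operator $LR-1$ is continuous and of finite rank, with range in
$C_c^\infty(B)$. It vanishes on every $f$ that is $L^2$-orthogonal to $\cK$.
\end{enumerate}
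\end{lemma}

\begin{proof}
Take $\zeta\in C_c^\infty(B)$ with integral 1. By~\cite{CM10}, there is a
pseudodifferential operator $J$ of order $-1$ such that
$\mathrm{div}\,Jf=f-\zeta\int f$ and $Jf$ is supported in the convex hull of
the supports of $f$ and $\zeta$. The Nullstellensatz, applied to the maximal
minors of the symbol, and Cramer's rule give $k$ such that
$\partial^\gamma\,\mathrm{Id}=LP_\gamma$ for all $|\gamma|=k$. Here $P_\gamma$
has constant coefficients and order $k-1$. Applying $J$ repeatedly, write
\begin{align*}
f=\sum_{|\gamma|=k}\partial^\gamma f_\gamma+Wf,
\end{align*}
where $f_\gamma$ is $k$ orders smoother than $f$, and $Wf$ is a combination of
derivatives of $\zeta$ of order less than $k$. It is the unique such
combination with the same moments of order less than $k$ as $f$. The operator
$R_0f=\sum P_\gamma f_\gamma$ has property~1, and $LR_0=1-W$.

Let $\cK$ consist of the polynomials of degree less than $k$ in the kernel of
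$L^*$. The space $L(C_c^\infty(B))$ contains every $f\in C_c^\infty(B)$ with
$Wf=0$. Therefore, it is exactly the annihilator of $\cK$ in $C_c^\infty(B)$.
Choose a linear map $R_1$ from the range of $W$ to $C_c^\infty(B)$ with
$LR_1w=w$ for $w\perp\cK$, and set $R=R_0+R_1W$.
\end{proof}

\begin{lemma}\label{lem_reg}
A torsion-free structure of class $W^{1,p}_{\rm loc}$ is smooth with respect to
its atlas of harmonic coordinates. This atlas is
$W^{2,p}_{\rm loc}$-compatible with the original one.
\end{lemma}

\begin{proof}
We argue as in~\cite{DK81}. Since $p>n$, harmonic coordinates exist and have
class $W^{2,p}$. In these coordinates, the section $\alpha$ of $\cO$ solves the
first-order system $d\alpha=0$, $\partial_j(\sqrt{\det g}\,g^{ij})=0$, which is
in divergence form. Its symbol is injective. Indeed, Lemma~\ref{lem_restr}
shows that the kernel of the symbol of the first equation consists of the forms
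$\xi\wedge i_Y\alpha$, and the second equation then gives $|\xi|^2Y=0$. As
$\alpha$ is H\"older continuous, Schauder estimates for difference quotients
yield smoothness. The transition maps are harmonic for a smooth metric, and
hence smooth.
\end{proof}

\section{The constraint equations}\label{sec_constraints}

Our first goal is to solve the equations $\Phi=0$ on a simplex in $\R^6$. Apply
Lemma~\ref{lem_Bog} to the operator $Lb=\ell(db)$ and the unit ball $B$. This
is possible by Lemma~\ref{lem_symbol}. Define $qf\in\cK^*$ by
$(qf)(Y)=\int Y\cdot f$. We will cancel the linear obstruction $qf$ by
quadratic terms.

\begin{lemma}\label{lem_bumps}
There are $z_1,\ldots,z_l\in C_c^\infty(B;\Lambda')$ with disjoint supports
such that $Lz_j=0$, the vectors $qQ(dz_j)$ span $\cK^*$, and
$\sum_jqQ(dz_j)=0$.
\end{lemma}

\begin{proof}
Put $G(\xi)=L(\xi)L(\xi)^T$ and
\begin{align*}
X(\xi)=\det G(\xi)\,\mathrm{Id}-L(\xi)^T\,\mathrm{adj}\,G(\xi)\,L(\xi).
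\end{align*}
This polynomial is homogeneous of degree 14, and $LX=0$. Take $\xi$ and $b$ as
in the second part of Lemma~\ref{lem_symbol}, and a nonzero
$\chi\in C_c^\infty(\R^6)$. The form
$z=X(\partial)\big(\lambda^{-15}\chi\sin(\lambda\,\xi\cdot x)\,b\big)$ solves
$Lz=0$, and
\begin{align*}
dz=-\det G(\xi)\,\chi\cos(\lambda\,\xi\cdot x)\,\xi\wedge b+O(\lambda^{-1}).
\end{align*}
As $\lambda\to\infty$, the vector $e(z)=\int Q(dz)$ tends to a positive
multiple of $Q(\xi\wedge b)$. Thus the vectors $e(z)$, for compactly supported
solutions $z$, lie in no closed half-space bounded by a hyperplane through~0.

It follows that the functionals $Y\mapsto e(z)\cdot Y(x)$, with $x\in B$,
generate $\cK^*$ as a convex cone. Choose finitely many pairs $(z_j,x_j)$ whose
functionals have 0 in the interior of their convex hull. This condition is
open, so we may take the points $x_j$ distinct. Replace $z_j$ by
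$s^{-2}z_j((x-x_j)/s)$. As $s\to0$, the supports become disjoint and $qQ(dz_j)$
converges to the chosen functional. For small $s$, these vectors span $\cK^*$
and satisfy a linear relation with positive coefficients. Multiply each $z_j$
by the square root of its coefficient.
\end{proof}

We write $C^a_F$ and $C^{1,a}_F$ for the H\"older spaces of functions on $\R^6$
supported in $F$. It is important that the number $\eta$ in the next result
does not depend on $F$.

\begin{proposition}\label{prop_face}
For every small $\delta>0$, there is $\eta>0$ with the following property. Let
$F\subset\R^6$ be a 6-simplex, and let $\theta:F\to\Lambda^3\oplus\Lambda^4$
and $u:F\to GL(6)$ be of class $C^a$. Assume that
$\epsilon=|u^*\theta-\theta_0|$ is less than $\eta$ on $F$ and vanishes on
$\partial F$. Then the map
\begin{align*}
C^{1,a}_F\ni b\longmapsto\Phi(u^*(\theta+db))\in C^a_F
\end{align*}
has a zero with $|u^*db|<\delta$ at which its derivative is surjective.
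\end{proposition}

\begin{proof}
We will choose $\eta$, then a number $\epsilon_0\in(0,\eta)$, and finally a
scale $s>0$. Take a maximal family of disjoint ellipsoids $x_i+s\,u(x_i)B$
contained in $F$. Introduce the coordinates $y$ by $x=x_i+s\,u(x_i)y$. In these
coordinates, we represent a potential $b$ by $s^{-1}u(x_i)^*b$, so that its
differential represents $u(x_i)^*db$.

Let $D_i=F\cap\{|y|\le r_i\}$. Here $r_i=4$ if
$\dist(x_i,\partial F)\ge\sqrt s$, and otherwise $r_i$ is a large constant
depending on $F$ and $u$. For small $s$, the sets $\{|y|\le r_i-1\}$ cover $F$.
Indeed, by maximality, the center of any such ellipsoid contained in $F$ has
$|y|\le3$ for some $i$, and all other points of $F$ are within $O(s)$ of both
$\partial F$ and such a center. Normalizing standard cutoff functions, we
obtain a partition of unity $\chi_i$ on $F$ subordinate to the convex sets
$D_i$.

Below, $C_i$ and the constants in $O(\cdot)$ on $D_i$ are independent of $s$,
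$\eta$ and $\epsilon_0$. They are universal if
$\dist(x_i,\partial F)\ge2\sqrt s$, and depend on $F$ and $u$ otherwise. The
overlap numbers and the derivatives of $\chi_i$ in $y$ obey bounds of this
kind. Put
\begin{align*}
t_i=(\epsilon(x_i)+\epsilon_0)^{1/3},\qquad
\|f\|=\max_i\,t_i^{-5/2}\|f\|_{C^a(D_i)},\qquad f\in C^a_F,
\end{align*}
where the H\"older norms are computed in $y$. Because $\epsilon$ vanishes on
$\partial F$, we can make $\max_iC_it_i^{1/2}$ as small as we like by choosing
the three parameters in the stated order, with $\eta$ universal. Also,
$t_j/t_i\to1$ uniformly as $s\to0$ when $D_j$ meets $D_i$.

Choose linear functionals $m_j$ on $\cK^*$ such that
$2\sum_jm_j(v)\,qQ(dz_j)=v$ for all $v\in\cK^*$. Given $f\in C^a_F$, work in
the $i$th coordinates and set $m_{ij}=m_j(q(\chi_if))$ and
\begin{align*}
Z_i=\sum_j(t_i+t_i^{-1}m_{ij})z_j,\qquad
W_i=R\Big(\chi_if-\sum_j(t_i^2+2m_{ij})Q(dz_j)\Big).
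\end{align*}
The argument of $R$ is supported in $D_i$ and orthogonal to $\cK$. Hence $W_i$
is supported in $D_i$, and
\begin{align}\label{cell_id}
L(Z_i+W_i)+Q(dZ_i)=\chi_if+t_i^{-2}\sum_jm_{ij}^2Q(dz_j).
\end{align}
Let $b(f)\in C^{1,a}_F$ be the sum of the potentials represented by $Z_i+W_i$.
It is an affine function of $f$. Define $\mathcal N$ by
\begin{align*}
\Phi\big(u^*(\theta+db(f))\big)=f+\mathcal N(f).
\end{align*}

Suppose $\|f\|\le1$. Then $m_{ij}=O(t_i^{5/2})$, while $Z_i=O(t_i)$ and
$W_i=O(t_i^2)$ in $C^{1,a}$. For small $s$, the quantities
$u^*\theta-\theta_0$ and $u(x_i)^{-1}u-1$ are $O(t_i^3)$ in $C^a(D_i)$. The
$Z_i$ have disjoint supports, so there are no quadratic interactions between
them. Summing~\eqref{cell_id} and using Taylor's formula, we get
$\mathcal N(f)=O(t_i^3)$ in $C^a(D_i)$.

A variation of $f$ of norm 1 varies $Z_i$ by $O(t_i^{3/2})$ and $W_i$ by
$O(t_i^{5/2})$. The last term in~\eqref{cell_id} then varies by $O(t_i^3)$.
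The remaining terms of $\mathcal N$ are quadratic terms containing some $W_j$,
cubic remainders, and terms containing one of the two quantities above. They
vary by $O(t_i^{7/2})$. Thus $\|\mathcal N\|$ and $\|D\mathcal N\|$ are at most
$\max_iC_it_i^{1/2}\le\frac12$ on the unit ball. The contraction principle
gives $f$ with $f+\mathcal N(f)=0$. The operator $1+D\mathcal N(f)$ is
invertible, which proves surjectivity. Finally, $|u^*db(f)|\le C_it_i<\delta$
on $D_i$.
\end{proof}

\begin{remark}
The use of nonlinear terms to cancel linear obstructions is borrowed from the
gluing theory for the constraints of general relativity, developed by S.~Czimek
and I.~Rodnianski~\cite{CR22} and, with localized bumps, by Y.~Mao, S.-J.~Oh
and Z.~Tao~\cite{MOT23}. There, the positive mass theorem restricts what can be
cancelled. Lemma~\ref{lem_symbol} shows that no such restriction exists here.
Spreading one local deformation over a fine net is a device of
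J.~Lohkamp~\cite{JL94}.
\end{remark}

Now let $M$ be a manifold of dimension $n\in\{7,8\}$ with a locally finite
smooth triangulation. Denote its $k$-skeleton by $K^k$, and put $K=K^{n-1}$.
The letter $P$ will always stand for a finite, possibly empty, union of closed
$n$-simplices.

\begin{proposition}\label{prop_skel}
For every $\delta>0$, there is $\eta>0$ with the following property. Let
$\alpha$ be a smooth section of $\cU$ with $|E(\alpha)|<\eta$ on $K$ and
$E(\alpha)=0$ on $K\cap P$. Then there is $b\in W^{2,p}_{\rm loc}$, vanishing
on $P$, such that:
\begin{enumerate}
\item $|db|<\delta$ and $\alpha+db\in\cO$ at all points of $K$;
\item for every smooth section $S$ of $\Lambda$ vanishing on $P$, there is
$\dot b\in W^{2,p}_{\rm loc}$, vanishing on $P$, with
$d\dot b-S\in T_{\alpha+db}\cO$ at all points of $K$.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with an extension procedure. Suppose that each $k$-simplex
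$\tau\not\subset P$, where $k<n$, carries a Whitney $C^{1,a}$-jet of a section
of $\Lambda'$, and that this jet vanishes on $\partial\tau$. Locally,
$\dist(x,\partial\tau)\le C|x-y|$ for $x\in\tau$ and
$y\in(P\cup K^k)\setminus\tau$ when $k>0$. So these jets and the zero jet on
$P$ form a Whitney jet on $P\cup K^k$. Its Whitney extension
$b$~\cite[Chapter~VI]{ES70} is locally $C^{1,a}$ and smooth off $K$, with
$|\partial^2b|\le C\dist(\cdot,K)^{a-1}$ locally. Since $(1-a)p<1$, it lies in
$W^{2,p}_{\rm loc}$.

In particular, let $w$ be a $C^a$ section of $I_{T\tau}$ on each $\tau$,
vanishing on $\partial\tau$. Write $w=\sum\nu^j\wedge b_j$ with orthonormal
conormals $\nu^j$ and $b_j$ of least norm. The jet with value 0 and
derivative $\sum\nu^j\otimes b_j$ yields $b$ with $db=w$ on the $k$-simplices.
We call this a \emph{normal correction}. We can arrange that
\begin{align}\label{normal_bound}
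|db|\le C\sup|w|+\eta\quad\mbox{on }M,
\end{align}
with $C$ universal. To do so, replace $b$ by $\chi b\,(1+|b|^2/h^2)^{-1/2}$.
Here $\chi$ is a cutoff equal to 1 near $P\cup K^k$ and supported close to this
set, and $h>0$ is small in the strong $C^1$ topology. The jet is unchanged, and
the covariant derivative is at most $\chi|\nabla b|+|dh|+h|d\chi|$.

Let $k\le7$ if $n=8$, and $k\le5$ if $n=7$. By Lemmas~\ref{lem_restr}
and~\ref{lem_symbol}, the space $I_V$ is transverse to $\cO$ for every
$k$-plane $V$. Apply the implicit function theorem in the orthogonal complement
of $I_V\cap T_{\Pi(\alpha)}\cO$ in $I_V$. For $|E(\alpha)|$ small, it gives a
smooth map $w(\alpha,V)\in I_V$ with $\alpha+w\in\cO$ and
$|w|\le C|E(\alpha)|$. The constants are universal by equivariance and
compactness of the Grassmannian. Successive normal corrections on
$K^0,K^1,\ldots$ therefore make $E$ vanish on these skeleta.
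By~\eqref{normal_bound}, their total size is at most $C\eta$. This proves
statement~1 for $n=8$.

For $n=7$, call the corrected form $\alpha'$. On each 6-simplex
$F\not\subset P$, choose a $C^a$ frame $u$ with
$u^*(\Pi(\alpha')|_{TF})=\theta_0$. It exists because $F$ is contractible.
Apply Proposition~\ref{prop_face} to $\theta=\alpha'|_{TF}$, with a small
$\delta'$ in place of $\delta$, and obtain $b_F$. Using a smooth local section
of $GL(6)\to\cC$, write $\theta+db_F=\gamma^*(\Pi(\alpha')|_{TF})$. The
automorphism $\gamma$ of $TF$ is $C^a$, equals 1 on $\partial F$, and satisfies
$|\gamma-1|\le C(\delta'+\eta)$. Extend it by the identity on the normal line.
Extend $b_F$ to be constant in a transverse coordinate, and apply the extension
procedure to its jet along $F$. One more normal correction makes the resulting
form equal to $\gamma^*\Pi(\alpha')$ on every $F$. Statement~1 follows if
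$\delta'$ and $\eta$ are small.

For statement~2, regard $S$ as a $C^a$ section of $\Lambda/T\cO$ over $K$. By
the same transversality, successive normal corrections reduce it to zero on $K$
if $n=8$, and on $K^5$ if $n=7$. In the latter case, the remainder $S'$ defines
an element $D\Phi(u^*S'|_{TF})$ of $C^a_F$ on each 6-simplex. We remove it by
the surjectivity in Proposition~\ref{prop_face}. What is left lies in the
subbundle $(T\cO+I_{TF})/T\cO$ and vanishes on $\partial F$. A normal
correction removes it.
\end{proof}

\section{Torsion-free structures}\label{sec_main}

We now pass from $K$ to a neighborhood of $K$. Identify each $n$-simplex
$\Delta$ with a Euclidean simplex whose barycenter is the origin. Then
$t\Delta$ makes sense for $t\le1$.

For $n=7$, identity~\eqref{Bianchi} makes the equation $E=0$ degenerate, and we
introduce an auxiliary unknown $f$. The divergence
$T\mapsto(\partial_jT^{ij})$ on symmetric tensors satisfies the hypothesis of
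Lemma~\ref{lem_Bog}. Let $R_\Delta$ be the operator given by that lemma for a
ball in $\frac12\Delta$. For a symmetric $T$, define the 4-form $A(\alpha)T$ by
\begin{align*}
\xi\wedge i_Y\varphi\wedge A(\alpha)T=g_\alpha(Y,T\xi)\,dx
\quad\mbox{for all }\xi,Y,
\end{align*}
where $dx$ is the coordinate volume form. This is well defined: the map
$\xi\otimes Y\mapsto\xi\wedge i_Y\varphi$ is onto $\Lambda^3$, and its kernel
consists of skew endomorphisms. By the product rule,
\begin{align}\label{BA}
\cB(A(\alpha)T)=g_\alpha(\cdot,\mathrm{div}\,T)\,dx+O(|\partial\varphi|\,|T|).
\end{align}
Given $f\in L^p(P;\R^7)$, let $A(\alpha)Rf$ be the sum of the forms
$A(\alpha)R_\Delta(f|_\Delta)$. It is a $W^{1,p}$ section of $N$ vanishing on
$K$. For $n=8$, the unknown $f$ and all terms containing it are omitted.

Let $W^{1,p}(P)$ be the space of restrictions to $P$ of $W^{1,p}$ sections of
$\Lambda$, with the quotient norm. For a section $\alpha$ of $\cU$ of class
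$W^{1,p}_{\rm loc}$, consider the map
\begin{align*}
\mathcal G_\alpha(b,f,u)=E(\alpha+db)-A(\alpha+db)Rf-\pi(\alpha+db)u
\in W^{1,p}(P).
\end{align*}
Here $b\in W^{2,p}$ and $u\in W^{1,p}$ are sections of $\Lambda'$ and $\Lambda$
supported in a compact neighborhood of $P$, the choice of which is immaterial.
Since $p>n$, this map is smooth near the origin. Its derivative there is
\begin{align*}
D_\alpha(b,f,u)=DE_\alpha(db)-A(\alpha)Rf-\pi(\alpha)u,
\end{align*}
and it depends continuously on $\alpha$ in the operator norm.

\begin{lemma}\label{lem_range}
If the constant $c$ defining $\cU$ is small enough, the range of $D_\alpha$ is
closed and has finite codimension.
\end{lemma}

\begin{proof}
Put $\mathcal Lb=(1-\pi(\alpha))DE_\alpha(db)$, an operator with values in $N$.
By Lemma~\ref{lem_restr}, its symbol at a real covector $\xi\ne0$ is surjective
if $n=8$ and $c$ is small. In that case, set $\cB=0$. If $n=7$, the range of
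the symbol has codimension 7. By~\eqref{alg_id}, it lies in the kernel of the
symbol of $\cB$, which also has codimension 7. In both cases, the symbols of
$\mathcal L$ and $\cB$ form an exact sequence of constant rank.

We claim that, given $\epsilon>0$ and a weakly null sequence $S_k$ in $W^{1,p}$
with fixed compact support, there is a bounded sequence $x_k$ with
\begin{align*}
\limsup\|D_\alpha x_k-S_k\|_{W^{1,p}(P)}\le\epsilon.
\end{align*}
Note that $S_k\to0$ uniformly. The variable $u$ absorbs all components tangent
to $\cO$, so we may assume $S_k$ takes values in $N$. If $n=7$, define $f_k$ on
each simplex by $g_\alpha(\cdot,f_k)\,dx=\cB S_k$, and subtract
$A(\alpha)Rf_k$ from $S_k$. Simplices outside $P$ contribute nothing on $P$.
The sequence $f_k$ is weakly null, so $Rf_k\to0$ uniformly. By~\eqref{BA} and
Lemma~\ref{lem_Bog}, we have reduced the claim to the case where
$\cB S_k\to0$ in $L^p$.

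Cover the support by balls of radius $r$ whose doubles have bounded overlap.
Take a subordinate partition of unity $\chi_i$, and let $o_r$ be the largest
oscillation of $\alpha$ on a doubled ball. Freeze $\mathcal L$, $\cB$ and $\pi$
at the centers to obtain $\mathcal L_i$, $\cB_i$ and $\pi_i$. Put
$S_{k,i}=(1-\pi_i)\chi_iS_k$. Let $b_{k,i}$ be the result of applying to
$S_{k,i}$ the Fourier multiplier given by the pseudoinverse of the symbol of
$\mathcal L_i$. Exactness and the Mikhlin multiplier theorem give, as
$k\to\infty$,
\begin{align*}
\|\partial b_{k,i}\|_p&\le C\|S_{k,i}\|_p=o(1),\qquad
\|\partial^2b_{k,i}\|_p\le C\|\chi_i\partial S_k\|_p+o(1),\\
\|S_{k,i}-\mathcal L_ib_{k,i}\|_{W^{1,p}}&\le C\|\cB_iS_{k,i}\|_p+o(1)
\le Co_r\|\chi_i\partial S_k\|_p+o(1),
\end{align*}
with $C$ independent of $r$. After subtracting constants, we have
$b_{k,i}\to0$ in $C^1_{\rm loc}$. Cut off $b_{k,i}$ in the doubled ball, and
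let $b_k$ be the sum over $i$. Every term in which a derivative falls on a
cutoff or a coefficient tends to 0 in $L^p$. Hence
\begin{align*}
\limsup\|\mathcal Lb_k-S_k\|_{W^{1,p}}\le Co_r\sup\|S_k\|_{W^{1,p}}.
\end{align*}
The claim follows by taking $r$ small.

If the lemma were false, reflexivity would give a weakly null sequence of unit
functionals $l_k$ on $W^{1,p}(P)$ with $\|D_\alpha^*l_k\|\to0$. Choose a
bounded sequence $S_k$ with $l_k(S_k)=1$. Pass to a subsequence and subtract
its weak limit, so that $S_k$ is weakly null and $l_k(S_k)\to1$. The claim
gives $\limsup l_k(S_k)\le\epsilon$, a contradiction.
\end{proof}

The next lemma eliminates the auxiliary unknown. It is our counterpart of the
uniqueness argument in~\cite{AP13}.

\begin{lemma}\label{lem_uniq}
Let $t\in[\frac12,1)$, and let $\alpha$ be a $W^{1,p}$ section of $\cU$ on
$\Delta$. Suppose that $d\alpha=0$ and $E(\alpha)=A(\alpha)Rf+\pi(\alpha)u$ on
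$\inter\Delta\setminus t\Delta$. Then $E(\alpha)=0$ on this set.
\end{lemma}

\begin{proof}
Applying $1-\pi(\alpha)$, we get $E(\alpha)=A(\alpha)Rf$. This settles the case
$n=8$. For $n=7$, formulas~\eqref{Bianchi} and~\eqref{BA} give
$|f|\le C|\partial\varphi|\,|R_\Delta f|$ on $\Delta\setminus t\Delta$. Let $s$
be the least number in $[t,1]$ such that $f=0$ almost everywhere on
$\Delta\setminus s\Delta$. Suppose $s>t$, and put
$Z=s\Delta\setminus s'\Delta$ with $t<s'<s$. The support property of
$R_\Delta$ implies $R_\Delta f=R_\Delta(1_Zf)$ on $Z$. As $R_\Delta$ is bounded
from $L^p$ to $L^\infty$, we obtain
\begin{align*}
\|f\|_{L^p(Z)}\le C\|\partial\varphi\|_{L^p(Z)}\|f\|_{L^p(Z)}.
\end{align*}
For $s'$ near $s$, this forces $f=0$ on $Z$, contrary to the choice of $s$. So
$f$ and $R_\Delta f$ vanish outside $t\Delta$.
\end{proof}

Fix $\delta>0$ such that $\alpha+w\in\cU$ whenever $|E(\alpha)|<\delta$ and
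$|w|<\delta$. Let $\eta<\delta$ be given by Proposition~\ref{prop_skel}. For a
family $t$ of numbers $t_\Delta\in(\frac12,1)$, indexed by $\Delta\subset P$,
put
\begin{align*}
P_t=P\setminus\bigcup_{\Delta\subset P}\inter(t_\Delta\Delta),\qquad
\cV_t=\bigoplus_{\Delta\subset P}C_c^\infty(\inter(t_\Delta\Delta);\Lambda).
\end{align*}
We call $(P,t,\alpha)$ \emph{admissible} if:
\begin{enumerate}
\item[(a)] $\alpha$ is a smooth section of $\cU$ over $M$, closed near $K$,
with $|E(\alpha)|<\eta$ on $K$;
\item[(b)] $\alpha$ is a torsion-free structure near $P_t$;
\item[(c)] the range of $D_\alpha$ and $\cV_t$ together span $W^{1,p}(P)$.
\end{enumerate}
By Lemma~\ref{lem_range}, a finite-dimensional subspace of $\cV_t$ suffices
in~(c). Hence (c) persists under $W^{1,p}$-small changes of $\alpha$.

\begin{proposition}\label{prop_step}
Let $(P,t,\alpha)$ be admissible, and let $P'\supset P$. Then there is an
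admissible triple $(P',t',\alpha')$ with $t'$ extending $t$. The forms $\alpha$
and $\alpha'$ have the same integrals over cycles in $K$. They are homotopic
through continuous sections of $\cU$, by a homotopy that can be made
arbitrarily small in $W^{1,p}$ on $P$.
\end{proposition}

\begin{proof}
Let $b$ be given by Proposition~\ref{prop_skel}. Choose a cutoff $\chi$ equal
to 1 near $K$ and supported where $|db|<\delta$ and $|E(\alpha)|<\delta$. Put
$\alpha_1=\alpha+\chi\,db$. This section of $\cU$ agrees with $\alpha$ on $P$,
and $E(\alpha_1)=0$ on $K$.

Let $P''$ be the union of the $n$-simplices meeting $P'$. Call those not
contained in $P$ \emph{new}. Let $\cV$ be the sum of $\cV_t$ and the spaces
$C_c^\infty(\inter\Delta;\Lambda)$ for new $\Delta$. The closure of $\cV$ in
$W^{1,p}(P'')$ contains every section vanishing on $K\cup P$. By~(b), it also
contains $E(\alpha_1)$.

We claim that the sum $\mathcal R$ of $\cV$ and the range of $D_{\alpha_1}$ is
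all of $W^{1,p}(P'')$. It is closed by Lemma~\ref{lem_range}. By~(c), any $S$
is congruent modulo $\mathcal R$ to a section vanishing on $P$. Such a section
is continuous, so truncation and mollification approximate it by smooth
sections vanishing on $P$. For a smooth $S$ of this kind, take $\dot b$ from
Proposition~\ref{prop_skel}. Then $D_{\alpha_1}(\dot b,0,-S)-S$ vanishes on
$K\cup P$. Hence $S\in\mathcal R$, and the claim follows.

Choose a finite-dimensional $V\subset\cV$ complementary to the range of
$D_{\alpha_1}$. The map $(b,f,u,v)\mapsto\mathcal G_{\alpha_1}(b,f,u)-v$, with
$v\in V$, has surjective derivative at the origin. By Graves's
theorem~\cite{LG50}, it takes every neighborhood of the origin onto a
neighborhood of $E(\alpha_1)$. The latter contains an element $v'\in\cV$. Thus
there is an arbitrarily small $b'\in W^{2,p}$ such that
$\alpha_2=\alpha_1+db'$ satisfies
\begin{align*}
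E(\alpha_2)=A(\alpha_2)Rf+\pi(\alpha_2)u+v+v'\quad\mbox{on }P''.
\end{align*}
For new $\Delta$, take $t'_\Delta$ so near 1 that, in a neighborhood of
$\Delta\setminus\inter(t'_\Delta\Delta)$, we have $\chi=1$ and $d\alpha=0$,
and $v'$ and all elements of $V$ vanish. Lemma~\ref{lem_uniq} shows that
$\alpha_2$ is a torsion-free structure near $P'_{t'}$; here we use
$P'\subset\inter P''$. For small $b'$, the form $\alpha_2$ satisfies~(c) on
$P''$, and hence on $P'$.

It remains to smooth $\alpha_2$. Near $K\cup P'_{t'}$, we have
$\alpha_2=\alpha+d\beta$ with $\alpha$ closed and $\beta=b+b'$. Take a compact
smooth neighborhood $X$ of $P'_{t'}$ near which this holds and $\alpha_2$ is
torsion-free. By Lemma~\ref{lem_reg}, the inclusion of $X$ is a
$W^{2,p}$-limit of maps $h_k$ that are smooth from the original atlas to the
harmonic one. For large $k$, the forms $h_k^*\alpha_2$ are smooth torsion-free
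structures cohomologous to $\alpha_2$ on $X$. They converge to $\alpha_2$ in
$W^{1,p}$.

Let $\beta_k$ be smooth approximations of $\beta$ in the strong $W^{2,p}$
topology. The forms $h_k^*\alpha_2-\alpha-d\beta_k$ are smooth and exact on
$X$, and tend to 0 in $W^{1,p}$. Hodge theory on $X$ provides smooth primitives
tending to 0 in $W^{2,p}$. Cut these off and add them to $\beta_k$. Now
$\alpha+d\beta_k$ is torsion-free near $P'_{t'}$. Define $\alpha'$ by patching
it, away from $K\cup P'_{t'}$, with a smooth approximation of $\alpha_2$. If
all the approximations are close enough, $(P',t',\alpha')$ is admissible. The
piecewise linear path through $\alpha$, $\alpha_1$ and $\alpha'$ is the
required homotopy.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{thm_main}
Let $M$ be an open manifold.
\begin{enumerate}
\item If $\dim M=7$, then, for any $a_3\in H^3(M;\R)$ and $a_4\in H^4(M;\R)$,
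every $G_2$-structure on $M$ is homotopic to a smooth torsion-free one with
$[\varphi]=a_3$, $[\psi]=a_4$ and holonomy $G_2$.
\item If $\dim M=8$, then, for any $a_4\in H^4(M;\R)$, every
$\Spin(7)$-structure on $M$ is homotopic to a smooth torsion-free one whose
4-form lies in $a_4$ and whose holonomy is $\Spin(7)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We postpone the assertions about holonomy. Let $\hat\alpha$ be the given
structure, and let $\gamma$ be a closed section of $\Lambda$ representing the
given classes. Triangulate $M$. Choose a section of the bundle of 1-jets of
$\Lambda'$ whose formal exterior derivative is $\hat\alpha-\gamma$. The
holonomic approximation theorem~\cite[Theorem~3.1.1]{EM02} says that this
section can be approximated, as closely as we like in the strong $C^0$ sense,
by the jet of a potential $b$ defined near $h(K)$, where $h$ is a
diffeomorphism isotopic to the identity. With a cutoff $\chi$ equal to 1 near
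$h(K)$, put
\begin{align*}
\alpha^{(0)}=h^*\big(\hat\alpha+\chi\,(\gamma+db-\hat\alpha)\big).
\end{align*}
Since $|E|$ is $GL(n)$-invariant, this form gives an admissible triple with
$P=\emptyset$. It has the same integrals over cycles in $K$ as $\gamma$.

Apply Proposition~\ref{prop_step} along an exhaustion of $M$, with rapidly
decreasing errors. The forms converge in $W^{1,p}_{\rm loc}$ to a section
$\alpha^{(\infty)}$ of $\cU$, and the homotopies concatenate to a homotopy from
$\hat\alpha$ to $\alpha^{(\infty)}$. The limit is a torsion-free structure on
the open set $U=M\setminus\bigcup t_\Delta\Delta$. This set deformation
retracts onto $K$, so $\alpha^{(\infty)}$ is cohomologous to $\gamma$ on it. By
Lemma~\ref{lem_reg}, the identity of $U$ is a $C^1$ diffeomorphism from the
original atlas to the harmonic one. Approximate it by a smooth diffeomorphism
in the strong $C^1$ topology, and pull back. We obtain a smooth torsion-free
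structure on $U$ with the correct periods. Applying $\Pi$ to the homotopy shows
that it is homotopic to $\hat\alpha|_U$ through structures.

Since $M$ is open, its identity map is isotopic through embeddings to an
embedding into $U$. One first pushes the barycenters to infinity along a
locally finite family of disjoint rays, and then retracts radially towards $K$;
see~\cite[Section~4.3]{EM02}. Pulling back by this embedding gives a
torsion-free structure on $M$ in the required homotopy and cohomology classes.

To obtain full holonomy, we use two known facts. On a simply connected
manifold, a torsion-free structure has full holonomy if and only if there are
no nonzero parallel 1-forms ($n=7$), or no nonzero parallel 1-forms or 2-forms
($n=8$); see~\cite{RB87,RBSS89}. Also, Ricci-flat metrics are real
analytic~\cite{DK81}. Hence all connected open subsets of a connected
Ricci-flat manifold have the same restricted holonomy~\cite[Chapter~II]{KN63}.

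Let $n=7$, and form $M'=M\#(S^4\times\R^3)$. The given structure extends from
the complement of a ball in $M$ to $M'$. Indeed, it amounts to a metric, a spin
structure and a unit spinor, and $S^7$ is 6-connected. Extend $a_3$ and $a_4$
so that $a_4$ is nonzero on $S^4$, and apply what we have proved to $M'$. If
$Y$ were a parallel unit vector field on a tubular neighborhood of $S^4$, then
\begin{align*}
\psi=\tfrac12(i_Y\varphi)^2+Y^\flat\wedge i_Y\psi
\end{align*}
would be exact there, as $H^1$ and $H^2$ vanish. So the holonomy is $G_2$. Pull
back by an embedding of $M$ into the complement of the ball that is isotopic to
the identity.

Let $n=8$. After a homotopy, we may assume that $\hat\alpha$ is isomorphic,
near one simplex $\Delta$, to a piece of the Bryant--Salamon structure with
holonomy $\Spin(7)$. The relative form of holonomic approximation keeps
$\alpha^{(0)}=\hat\alpha$ near $\Delta$. Then
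$(\Delta,\frac34,\alpha^{(0)})$ is admissible. To check~(c), take a functional
annihilating the closed range of $D_{\alpha^{(0)}}$. It is a distributional
section of $N^*$ supported in $\Delta$ and annihilated by $\mathcal L^*$. Near
$\Delta$, this operator has injective symbol and analytic coefficients in
suitable coordinates. So the distribution is analytic, and hence zero.

Start the induction with this triple. Then $\alpha^{(\infty)}$ is as close as
we like to $\hat\alpha$ in $W^{1,p}$ on a fixed ball in
$\inter\Delta\setminus\frac34\Delta$. A sufficiently close structure has no
nonzero parallel 1-forms or 2-forms on this ball. Otherwise, a sequence of unit
parallel forms would be bounded in $W^{1,p}$, and a subsequence would converge
uniformly to a unit parallel form for $\hat\alpha$. Thus the holonomy is
$\Spin(7)$ on the connected set $U$, and therefore on the copy of $M$ in $U$.
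\end{proof}

\begin{remark}
An open manifold of dimension 7 or 8 has a structure exactly when it is
oriented and spin, because a spinor bundle of rank 8 over it has a nowhere
vanishing section. This is consequently the only obstruction to a metric with
exceptional holonomy and given periods. Completeness cannot be added to
Theorem~\ref{thm_main}. For example, the Cheeger--Gromoll splitting theorem
excludes it when $M$ has more than one end.
\end{remark}

\section{The case of a closed 6-manifold}\label{sec_closed}

We finish with equations~\eqref{intro_HF}. Recall that a 6-manifold has an
$SU(3)$-structure if and only if it is oriented and spin.

\begin{theorem}\label{thm_HF}
Let $\Sigma$ be a connected 6-manifold without boundary, closed or not. For any
$a_3\in H^3(\Sigma;\R)$ and $a_4\in H^4(\Sigma;\R)$, every $SU(3)$-structure on
$\Sigma$ is homotopic to a smooth half-flat structure $(\omega,\Omega)$ with
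\begin{align*}
[\mathrm{Re}\,\Omega]=a_3,\qquad[\tfrac12\omega^2]=a_4.
\end{align*}
Moreover, $(\omega,\Omega)$ is induced by an embedding of $\Sigma$ in a
manifold with holonomy $G_2$.
\end{theorem}

\begin{proof}
The given structure $(\hat\omega,\hat\Omega)$ defines the $G_2$-structure
$dr\wedge\hat\omega+\mathrm{Re}\,\hat\Omega$ on the open manifold
$\Sigma\times\R$. Apply Theorem~\ref{thm_main} to it. Any $G_2$-structure on
$\Sigma\times\R$ induces an $SU(3)$-structure on $\Sigma\times\{0\}$ by
\begin{align*}
\omega=(i_\nu\varphi)|_\Sigma,\qquad\mathrm{Re}\,\Omega=\varphi|_\Sigma,
\qquad\tfrac12\omega^2=\psi|_\Sigma,
\end{align*}
where $\nu$ is the unit normal with $dr(\nu)>0$. This construction is
continuous in $\varphi$, so it turns the homotopy of $G_2$-structures into a
homotopy of $SU(3)$-structures. The last two formulas show that its endpoint is
half-flat and has the prescribed classes.
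\end{proof}

\end{document}
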